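\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bR}{\mathbf R}
\newcommand{\cF}{\mathcal F}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\cR}{\mathcal R}
\newcommand{\cN}{\mathcal N}
\newcommand{\sh}{\mathsf h}
\newcommand{\sS}{\mathsf S}
\newcommand{\sG}{\mathsf G}
\newcommand{\sU}{\mathsf U}
\newcommand{\sa}{\mathsf a}
\newcommand{\fz}{\mathfrak z}
\newcommand{\ve}{\varepsilon}
\newcommand{\jap}[1]{\langle #1\rangle}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

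\begin{document}

\title{Radiation damping without the Fermi Golden Rule\\ and at the threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Small solutions of the cubic Klein--Gordon equation in three dimensions are studied for potentials with one bound state and a regular threshold. Neither a Fermi Golden Rule nor a non-resonance condition is assumed. We prove that every small finite energy solution is asymptotically the sum of a free wave and a time-periodic solution, possibly zero, with modulated phase. We also find the decay law in the previously open case where the mass is an odd multiple $N\omega$ of the bound state frequency. If an explicit constant is nonzero, the amplitude of the bound state is asymptotic to a multiple of $t^{-1/(2N-1)}$ for the defocusing equation and of $t^{-1/(2N+2)}$ for the focusing one.
\end{abstract}

\section{Introduction}\label{sec1}

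This paper concerns the decay of a bound state under a nonlinear perturbation. We consider small real solutions of
\begin{equation}\label{KG}
\partial_t^2u+Hu=\lambda u^3,\qquad H=-\Delta+V+m^2,\qquad x\in\bR^3,\quad\lambda=\pm1,
\end{equation}
where $H$ has a single eigenvalue $\omega^2\in(0,m^2)$, with normalized eigenfunction $\varphi$. The linear equation has the periodic solutions $a\varphi\cos\omega t$. The nonlinearity creates the frequencies $n\omega$ with $n$ odd, and those above $m$ can carry energy to infinity. The problem is to describe the long time behaviour of $u$, and in particular of the amplitude
\begin{equation}\label{amp}
\sa(t)=\bigl(\jap{\varphi,u(t)}^2+\omega^{-2}\jap{\varphi,\partial_tu(t)}^2\bigr)^{1/2}.
\end{equation}

The mechanism was identified by Sigal \cite{Si}. Soffer and Weinstein \cite{SW} proved that $\sa(t)=O(t^{-1/4})$ for localized data if $3\omega>m$ and the Fermi Golden Rule (FGR) constant $\jap{\varphi^3,\delta(H-9\omega^2)\varphi^3}$ is nonzero. The rate is sharp \cite{AS}. Bambusi and Cuccagna \cite{BC} proved scattering in the energy space, for any number of eigenvalues, under non-resonance and FGR conditions. Lei, Liu and Yang \cite{LLY} obtained the sharp rate $t^{-1/(2N-2)}$ when $(N-2)\omega<m<N\omega$ with $N$ odd and the FGR constant of the $N$-th harmonic is nonzero. There are extensions to several eigenvalues \cite{LLY2}, to quadratic nonlinearities \cite{LP}, and to lower dimensions \cite{Fan,CDKP}.

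These results require that the first harmonic to reach the continuous spectrum lies in its interior and has a nonzero FGR constant. Two questions are therefore left open. The first is what can be said with no FGR condition at all. The results of this kind known to us concern other models: a nonlinearity concentrated at a point \cite{KK}, or convergence to a compact attractor which is not identified \cite{Tao}. The second question is the decay law when $m=N\omega$, so that a harmonic lies at the threshold, where the density of states vanishes. This case is excluded by hypothesis (H3) of \cite{BC}, and it is stated as unsolved in the first remark after the main theorem of \cite{LLY}.

Our main results, Theorems~\ref{resol} and~\ref{decay}, answer these two questions. For every value of $m/\omega$, and with no FGR condition, each small solution resolves into a free wave and a periodic solution. Hence small periodic solutions are the only obstruction to scattering. At the threshold the decay law depends on the sign of the nonlinearity. For example, if $m=3\omega$ then
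\[
\sa(t)\sim C_-t^{-1/5}\quad(\lambda=-1),\qquad\sa(t)\sim C_+t^{-1/8}\quad(\lambda=1).
\]
The decay laws require that an explicit constant is nonzero, and we verify this for classes of potentials covering every $N$ and both signs. We do not decide whether nonzero small periodic solutions exist for some $V$.

The idea behind the proofs comes from the work of Cornean, Jensen and Nenciu \cite{CJN} on linear resonances. They observe that when the trace of the coupling on the energy shell vanishes, one can divide by the energy denominator. The Rayleigh--Schr\"odinger correction then exists, and the corrected state obeys a more accurate decay law. We \emph{force} this situation for all harmonics at once, by subtracting from each source an extension of its own trace at the shifted frequency. This gives a localized periodic profile which solves \eqref{KG} up to the subtracted term. That term is controlled by its own trace, so the coercivity usually assumed as the FGR holds by construction.

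Several other ingredients have a known origin. Division of a function with vanishing trace goes back to Agmon \cite{Ag}. Modulation around a corrected profile of finite order is the refined profile method of Cuccagna and Maeda \cite{CM}, and conservation laws were used to obtain the sign of the damping in \cite{CMi}. The translation representation is due to Lax and Phillips \cite{LaP}. For linear problems, the form of the FGR at thresholds was found by Jensen and Nenciu \cite{JN}. In related field models, a harmonic crossing the threshold and a vanishing FGR constant have been studied formally and numerically in \cite{Do} and \cite{IM}, respectively.

Section~\ref{sec2} states the results and the two lemmas on which they rest. The proofs are in Section~\ref{sec3}. Section~\ref{sec4} applies the results to potential wells. An appendix supplies the estimates for the generalized Fourier transform.

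\section{Results and outline of the proofs}\label{sec2}

We write $X\lesssim Y$ if $X\le CY$ with $C$ depending only on $V$, $m$ and fixed parameters, and $X\asymp Y$ if also $Y\lesssim X$. The norm of $L^p$ is $\norm\cdot_p$. The spaces $L^{2,s}$ and $H^{j,s}$ are $L^2$ and $H^j$ with weight $\jap x^s$. Harmonic indices $n$ are odd and positive. We fix $\sigma=7/5$ and $\nu=51/100$, and put $h=-\Delta+V$.

\begin{assumption}\label{ass}
$V$ is a real Schwartz function. The operator $H=h+m^2$ has exactly one eigenvalue $\omega^2$, and $0<\omega<m$. The equation $h\psi=0$ has no nonzero solution tending to zero at infinity.
\end{assumption}

This assumption is in force throughout. We take $\varphi>0$ and set $P=1-\jap{\varphi,\cdot}\varphi$ and $B=H^{1/2}$. The operators $B^{\pm1}$ are pseudodifferential of order $\pm1$, so $\norm{Bf}_{L^{2,s}}\asymp\norm f_{H^{1,s}}$ and $\norm{Bf}_{6/5}\asymp\norm f_{W^{1,6/5}}$. We use three further known facts.

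First, data of small norm $\ve$ in $H^1\times L^2$ give a global solution whose norm remains $O(\ve)$, and the energy $\cE=\frac12\norm{\partial_tu}_2^2+\frac12\norm{Bu}_2^2-\frac\lambda4\norm u_4^4$ is conserved (see \cite[Section 3]{BC}).

Second, Yajima's theorem on wave operators \cite{Ya} and the free dispersive estimate give $\norm{e^{itB}Pf}_6\lesssim|t|^{-1}\norm f_{W^{5/3,6/5}}$ for $|t|\ge1$ (see \cite[Lemma 2.1]{LLY}). Together with Sobolev's inequality this yields
\begin{equation}\label{disp}
\norm{e^{itB}B^{-2}Pf}_6\lesssim\jap t^{-1}\norm f_{6/5},\qquad t\in\bR.
\end{equation}

Third, let $R_0(\rho)$ have the kernel $e^{i\rho|x-y|}/(4\pi|x-y|)$. For $s\ge2$ the inverse $M(\rho)=(1+VR_0(\rho))^{-1}$ exists on $L^{2,s}$ and is bounded uniformly in $\rho\in\bR$. At $\rho=0$ this is Assumption~\ref{ass}. The generalized Fourier transform $\cF f(\xi)=(M(|\xi|)f)^\wedge(\xi)$ vanishes on $\varphi$, is unitary from $PL^2$ onto $L^2$, and turns $h$ into $|\xi|^2$, see \cite{Ag}. With $\sh=L^2(\mathbf S^2)$, the trace operator is
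\[
\Gamma(E)f=\sqrt{Ek}\,(\cF f)(k\,\cdot)\in\sh,\qquad k=\sqrt{E^2-m^2},\quad E>m.
\]
We put $\Gamma(E)=0$ for $E\le m$. Then $\int\norm{\Gamma(E)f}_\sh^2\,dE=\norm{Pf}_2^2$.

We begin with the division step. For $E>0$, $E\ne m$, let
\[
\kappa=|E^2-m^2|^{1/2},\qquad d=d(E)=\kappa/\jap\kappa .
\]
Fix a real smooth $\chi$, equal to one near zero and supported where $|\cdot|<\min(1/4,\omega/2)$. Put $\chi_E(\rho)=\chi((\rho-\kappa)/d)$ if $E>m$, and $\chi_E=0$ if $E<m$. For real $f\in L^{2,4}$ let $g_E(\xi)=\chi_E(|\xi|)\,\cF f(\kappa\xi/|\xi|)$ and
\begin{equation}\label{SG}
\sG_Ef=\re\cF^*g_E,\qquad
\sS_Ef=\re\cF^*\Bigl(\frac{\cF f-g_E}{|\xi|^2+m^2-E^2}\Bigr).
\end{equation}
Thus
\begin{equation}\label{hom}
(H-E^2)\sS_Ef=Pf-\sG_Ef,
\end{equation}
and $\sG_Ef$ depends only on $\Gamma(E)f$. When this trace vanishes, $\sS_Ef$ is the reduced resolvent applied to $f$, as in \cite{CJN}.

\begin{proposition}\label{div}
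For real $f\in L^{2,4}$, the vectors $\sS_Ef$, $\sG_Ef$ and $\Gamma(E)f$ are $C^1$ in $E\neq m$ in the norms below. For $s\in\{0,\sigma\}$,
\begin{gather}
\norm{\sS_Ef}_\infty+d\norm{\jap x^2\sS_Ef}_\infty+\jap E^{-2}d^{1/2+s}\norm{\sS_Ef}_{H^{2,s}}\lesssim\norm f_{L^{2,4}},\label{Sest}\\
\norm{\Gamma(E)f}_\sh+\jap E^{-1}\norm{B\sG_Ef}_{6/5}\lesssim d^{1/2}\norm f_{L^{2,4}}.\label{Gest}
\end{gather}
The same bounds hold for $d^2\partial_E\sS_E$, $d^2\partial_E\Gamma(E)$ and $d^2\partial_E\sG_E$.
\end{proposition}

For a Banach space $X$, let $\cC_p(X)$ be the space of series $f=\sum_nf_n\cos n\theta$ with norm $\sum_nn^p\norm{f_n}_X$. The corrected bound state is given by the next proposition.

\begin{proposition}\label{prof}
There is $a_0>0$, and for $0<a<a_0$ there are a frequency $\Omega(a)$ and a real function $\phi(a,\theta)=a\varphi\cos\theta+\psi(a,\theta)$, both $C^1$ in $a$, with the following properties. If $F=\lambda\phi^3=\sum_nF_n\cos n\theta$, then
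\begin{equation}\label{profeq}
(\Omega^2\partial_\theta^2+H)\phi=\lambda\phi^3-G,\qquad G=\sum_n\sG_{n\Omega}F_n\cos n\theta .
\end{equation}
Moreover, for $s\in\{0,\sigma\}$,
\begin{gather}
\Omega^2=\omega^2-\tfrac34\lambda\norm\varphi_4^4\,a^2+O(a^4),\qquad|\Omega'|\lesssim a,\qquad|\phi|\lesssim a\jap x^{-2},\label{Om}\\
\norm F_{\cC_5(L^{2,4})}+a\norm{\partial_aF}_{\cC_4(L^{2,4})}\lesssim a^3,\label{Fest}\\
\norm\psi_{\cC_3(H^{2,s})}+a\norm{\partial_a\psi}_{\cC_2(H^{2,s})}\lesssim a^{5/2-s}.\label{psiest}
\end{gather}
\end{proposition}

At $a=0$ we set $\Omega=\omega$ and $\phi=G=0$. We regard $\phi$ and $G$ as functions of $z=ae^{i\theta}$, and define
\begin{equation}\label{gamma}
\Phi(z)=(\phi,\Omega\partial_\theta\phi),\qquad T_n=\Gamma(n\Omega)F_n,\qquad\gamma(a)=\frac\pi4\sum_n\norm{T_n}_\sh^2 .
\end{equation}
The continuous function $\gamma$ replaces the FGR constant. It will turn out to be the power radiated at amplitude $a$. Let
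\[
Z=\{a\in[0,a_0):\gamma(a)=0\}.
\]
If $a\in Z$ then $G=0$, and $\phi(a,\Omega(a)t+\theta_0)$ is a periodic finite energy solution of \eqref{KG}. Our first main result needs nothing beyond Assumption~\ref{ass}.

\begin{theorem}\label{resol}
Let $u$ solve \eqref{KG} with data of sufficiently small norm $\ve$ in $H^1\times L^2$. There are $a_+\in Z$ with $a_+\lesssim\ve$, a real $C^1$ function $\theta$ with $\dot\theta(t)\to\Omega(a_+)$, and a finite energy solution $u_+$ of $(\partial_t^2-\Delta+m^2)u_+=0$, such that
\[
\lim_{t\to\infty}\bigl\lVert(u,\partial_tu)(t)-\Phi(a_+e^{i\theta(t)})-(u_+,\partial_tu_+)(t)\bigr\rVert_{H^1\times L^2}=0 .
\]
If $u$ is periodic in time, then $u=\phi(a,\Omega(a)t+\theta_0)$ with $a\in Z$. In particular, all sufficiently small solutions scatter if and only if $0$ is isolated in $Z$, that is, if and only if there are no arbitrarily small nonzero periodic solutions.
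\end{theorem}

We turn to decay laws, in three cases where the usual FGR constant is zero. Here $N\ge3$ is odd.
\begin{itemize}
\item[(a)] $m=N\omega$ and $\lambda=-1$.
\item[(b)] $m=N\omega$ and $\lambda=1$.
\item[(c)] $m<3\omega$ and $\Gamma(3\omega)\varphi^3=0$.
\end{itemize}
The leading Rayleigh--Schr\"odinger coefficients are defined by $\varphi_1=\varphi$ and
\begin{equation}\label{RS}
\Xi_n=\frac\lambda4\sum_{i+j+l=n}\varphi_i\varphi_j\varphi_l,\qquad(H-n^2\omega^2)\varphi_n=\Xi_n,\qquad n\ge3.
\end{equation}
In cases (a) and (b) we take, for $n\le N$, the solution $\varphi_n$ which tends to zero at infinity. This defines $\Xi_n$ for $n\le N+2$. In case (c), Proposition~\ref{div} provides a solution $\varphi_3\in L^2$, and hence $\Xi_5$. Let $\psi_0$ be the solution of $h\psi_0=0$ which tends to one at infinity.

\begin{proposition}\label{asym}
In each of the three cases, as $a\to0$,
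\begin{equation}\label{mu}
\gamma(a)=\gamma_0a^{\mu+2}+o(a^{\mu+2}),\qquad\norm{BG}_{6/5}\lesssim a^{1+\mu/2},
\end{equation}
where
\begin{align*}
\text{\rm(a)}\quad&\mu=2N-1,&\gamma_0&=\frac{\sqrt3\,Nm}{16\pi}\,\norm\varphi_4^2\,\jap{\psi_0,\Xi_N}^2,\\
\text{\rm(b)}\quad&\mu=2N+2,&\gamma_0&=\frac\pi4\norm{\Gamma((N+2)\omega)\,\Xi_{N+2}}_\sh^2,\\
\text{\rm(c)}\quad&\mu=8,&\gamma_0&\ge\frac\pi4\norm{\Gamma(5\omega)\,\Xi_5}_\sh^2 .
\end{align*}
\end{proposition}

\begin{theorem}\label{decay}
Suppose that \eqref{mu} holds with $\mu\ge5$ and $\gamma_0>0$. Then all sufficiently small finite energy solutions scatter. Moreover, let $C_0,\delta>0$. If $\sa(0)>0$ is sufficiently small and
\[
\norm{u(0)}_{W^{2,6/5}}+\norm{\partial_tu(0)}_{W^{1,6/5}}\le C_0\,\sa(0),
\]
then, with $A(t)=\bigl(\sa(0)^{-\mu}+\mu\gamma_0\omega^{-2}t\bigr)^{-1/\mu}$,
\begin{equation}\label{law}
\sup_{t\ge0}\Bigl|\frac{\sa(t)}{A(t)}-1\Bigr|\le\delta,\qquad\lim_{t\to\infty}\frac{\sa(t)}{A(t)}=1,
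\end{equation}
and $\norm{Pu(t)}_6\lesssim\sa(0)\jap t^{-1/2}+A(t)^2$.
\end{theorem}

\begin{remark}
\begin{itemize}
\item[(i)] The role of the sign is visible in \eqref{Om}. For $\lambda=-1$ the harmonic $N\Omega$ lies above $m$ by a distance of order $a^2$, and the density of states contributes one extra power of $a$ to $\gamma$. For $\lambda=1$ it lies below $m$, and the energy is radiated by the next harmonic.
\item[(ii)] The data in Theorem~\ref{decay} include those of \cite{LLY}, where the same kind of condition is imposed in $(W^{2,1}\cap W^{2,2})\times(W^{1,1}\cap W^{1,2})$. Our decay and smoothness assumption on $V$ is stronger than the ones in \cite{SW,BC,LLY}.
\end{itemize}
\end{remark}

Both theorems follow from two lemmas. Let $I=[t_1,t_2]$, and let $z=ae^{i\theta}$ be any $C^1$ path in the disc $|z|<a_0$. Put
\[
\fz=\dot z-i\Omega(a)z,\qquad\alpha_I=\sup_Ia,\qquad\gamma_I=\int_I\gamma(a(t))\,dt .
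\]
For a function $v\colon I\to PL^2$ put
\[
\cL_I=\norm v_{L^2(I;L^{2,-\sigma})},\qquad\cS_I=\norm{B^{-1}v}_{L^3(I;L^6)}+\norm{B^{-1}v}_{L^\infty(I;L^6)} .
\]
The constants below do not depend on $I$ or on the path. The first lemma bounds the wave produced by $G$ in terms of $\gamma$ alone, however degenerate $\gamma$ may be.

\begin{lemma}\label{lin}
If $\dot v=-iBv+icG(z(t))+Pf_1+Pf_2$ with $c\in\{0,1\}$ and $v(t_1)\in PL^2$, then
\[
\norm v_{L^\infty(I;L^2)}+\cL_I+\cS_I\lesssim\norm{v(t_1)}_2+c\gamma_I^{1/2}+\norm{f_1}_{L^2(I;L^{2,\sigma})}+\norm{f_2}_{L^1(I;L^2)} .
\]
\end{lemma}

The second shows that this wave carries the energy $\gamma_I$, up to errors which will be of higher order.

\begin{lemma}\label{rad}
Let $D_I=\int_Ie^{itB}G(z(t))\,dt$ and $e_I=\alpha_I^{5/2}+\norm\fz_{L^2(I)}$. Then
\begin{equation}\label{rad1}
\bigl|\norm{D_I}_2-(2\gamma_I)^{1/2}\bigr|\lesssim e_I .
\end{equation}
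If $I$ and $I'$ have disjoint interiors, then
\begin{equation}\label{rad2}
|\jap{D_I,D_{I'}}|\lesssim e_I\norm{D_{I'}}_2+e_{I'}\norm{D_I}_2+e_Ie_{I'} .
\end{equation}
\end{lemma}

Since the total energy is bounded, Lemma~\ref{rad} bounds $\gamma_I$, and Lemma~\ref{lin} then closes the estimates. This gives Theorem~\ref{resol}. A more precise form of the same energy balance gives Theorem~\ref{decay}.

Three related questions are not settled here.
\begin{itemize}
\item[(i)] We do not know whether $0$ can be an accumulation point of $Z$. If it cannot, Theorem~\ref{resol} gives scattering for every potential satisfying Assumption~\ref{ass}.
\item[(ii)] With several eigenvalues the profile would be quasi-periodic, and small divisors appear in Proposition~\ref{prof}.
\item[(iii)] If $h$ has a zero resonance, both \eqref{disp} and Proposition~\ref{div} have to be replaced.
\end{itemize}

\section{Proofs}\label{sec3}

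\subsection{Proof of Proposition \ref{div}}

We use the notation of Appendix~\ref{app}. Let $\norm f_{L^{2,4}}=1$ and $\rho=|\xi|$. Since $|\partial_E\kappa|\lesssim1/d$, we may replace $d^2\partial_E$ by $d\,\partial_\kappa$. The bounds for $\Gamma(E)=\sqrt{E\kappa}\,\tau_\kappa M(\kappa)$ follow from \eqref{trace}.

Write the fraction in \eqref{SG} as $g^*+\sum_{r\in\Lambda}g^r$, where
\[
g^r=\frac{\beta_r(1-\chi_E)}{\rho^2+m^2-E^2}\,\cF f,\qquad
g^*(\rho\vartheta)=\frac{\chi_E(\rho)}{\rho+\kappa}\int_0^1(\partial_\rho\cF f)\bigl((\kappa+t(\rho-\kappa))\vartheta\bigr)\,dt
\]
for $\vartheta\in\mathbf S^2$. Put $b_r=(r+\kappa)^{-1}(d+|r-\kappa|)^{-1}$ and $c_r=\norm{\cF f}_{4,r}$. If $E>m$, then $|\rho-\kappa|\gtrsim d+|r-\kappa|\ge d_r$ on the support of $g^r$. If $E<m$, the denominator is $\rho^2+\kappa^2$. In both cases the factor multiplying $\cF f$ is $O(b_r)$, and so are its derivatives with respect to $d_r\partial_\xi$ and $d\,\partial_\kappa$. Hence
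\begin{equation}\label{piece}
\norm{g^r}_{2,r}+d\norm{\partial_\kappa g^r}_{2,r}\lesssim b_rc_r .
\end{equation}
The function $g^*$ satisfies \eqref{piece} with $r=\kappa$. To see this, differentiate under the integral in polar coordinates. At most four derivatives fall on $\cF f$, and the substitution $\rho\mapsto\kappa+t(\rho-\kappa)$ multiplies $L^2$ norms by $O(t^{-1/2})$, which is integrable.

By Lemma~\ref{shell}(ii), the image of each piece under $\cF^*$ has norms in $L^\infty$, $\jap x^{-2}L^\infty$ and $L^{2,s}$ bounded by a constant times
\[
rd_r^2b_rc_r,\qquad rb_rc_r,\qquad d_r^{3/2-s}b_rc_r ,
\]
respectively. For $r\le1$ we have $c_r\lesssim1$ and $b_r\lesssim(r+d)^{-2}$. These radii form a geometric sequence and $s<3/2$, so the three sums are $O(1)$, $O(d^{-1})$ and $O(d^{-1/2-s})$. The piece $g^*$ obeys the same bounds, because $b_\kappa=1/(2\kappa d)$. For $r>1$ we have $rb_r\lesssim\jap{r-\kappa}^{-1}$, and the sums are $O(1)$ by Cauchy--Schwarz and Lemma~\ref{shell}(i).

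Next, $g_E=\chi_E\cF f-(\rho^2-\kappa^2)g^*$, so $\norm{g_E}_{2,\kappa}+d\norm{\partial_\kappa g_E}_{2,\kappa}\lesssim1$. Lemma~\ref{shell}(ii) gives $\norm{\jap{dx}^2B^j\sG_Ef}_2\lesssim E^jd^{3/2}$ for $j=0,1$, and the same for the derivative. As $\norm{\jap{dx}^{-2}}_3\lesssim1/d$, this proves \eqref{Gest}. It also shows that $\norm{\sG_Ef}_{L^{2,s}}\lesssim1$, so \eqref{hom} and its derivative turn the $L^{2,s}$ bounds into the stated $H^{2,s}$ bounds.

Finally, for $f\in L^{2,5}$ the same computation bounds the second derivatives in $E$, locally uniformly. The $C^1$ property for $f\in L^{2,4}$ follows by density. \qed

\subsection{Proof of Proposition \ref{prof}}

Let $b_0=\frac34\lambda\norm\varphi_4^4$. For $|b-b_0|\le|b_0|/2$ and small $a>0$ define $\Omega>0$ by $\Omega^2=\omega^2-a^2b$. Uniformly in $n$,
\begin{equation}\label{dn}
d(n\Omega)\asymp1\quad\text{if }n\omega\ne m,\qquad d(n\Omega)\asymp a\quad\text{if }n\omega=m .
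\end{equation}
For a real series $f=\sum_nf_n\cos n\theta$ put
\[
\sU_\Omega f=\sum_n\sS_{n\Omega}f_n\cos n\theta+\sum_{n\ge3}\frac{\jap{\varphi,f_n}}{\omega^2-n^2\Omega^2}\,\varphi\cos n\theta .
\]
We solve the system
\begin{equation}\label{fix}
f=\lambda(\varphi\cos\theta+a^2\sU_\Omega f)^3,\qquad b=\jap{\varphi,f_1}.
\end{equation}
Given a solution, set $\psi=a^3\sU_\Omega f$. Then $F=a^3f$, and \eqref{hom} gives \eqref{profeq}.

By \eqref{Sest} and \eqref{dn}, $\sU_\Omega$ maps $\cC_p(L^{2,4})$ into $\cC_p(L^\infty)$ with norm $O(1)$, and into $\cC_p(\jap x^{-2}L^\infty)$ with norm $O(1/a)$. Both $\partial_b(n\Omega)$ and $a\partial_a(n\Omega)$ are $O(na^2)$, and $a^2\lesssim d(n\Omega)^2$. So the strong derivatives $\partial_b\sU_\Omega$ and $a\partial_a\sU_\Omega$ obey the same bounds as maps from $\cC_{p+1}$ to $\cC_p$.

Expand the cube in \eqref{fix}. In terms containing a factor $\varphi$ we use the first bound for $\sU_\Omega$. In the remaining term we use the second bound and $\jap x^{-6}\in L^{2,4}$, so this term is $O(a^3)$. Let $f^0=\lambda\varphi^3\cos^3\theta$. On the unit ball about $f^0$ in $\cC_5(L^{2,4})$, the cube equals $f^0+O(a^2)$. Its differential in $f$ has norm $O(a^2)$ on both $\cC_5(L^{2,4})$ and $\cC_4(L^{2,4})$. Hence the first equation has a unique solution $f(a,b)$ in this ball, continuous in $(a,b)$. Subtracting the equations for two values of the parameters shows that it is $C^1$ in $\cC_4(L^{2,4})$, with $\norm{\partial_bf}+a\norm{\partial_af}\lesssim a^2$ in that space.

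Since $\jap{\varphi,f_1^0}=b_0$, the second equation is now a contraction in $b$. Its solution is $C^1$, with $b=b_0+O(a^2)$ and $b'=O(a)$. The bounds \eqref{Om}--\eqref{psiest} follow from these estimates, \eqref{Sest} and \eqref{dn}. \qed

\subsection{Proof of Lemma \ref{lin}}\label{sublin}

We first describe $G$ in the spectral representation. The set of $n$ with $E_n:=n\Omega(a)>m$ does not depend on small $a>0$, and only these $n$ occur below. Put $\delta_n=d(E_n)^2$ and $k_n=(E_n^2-m^2)^{1/2}$. By Lemma~\ref{shell}(iv),
\begin{equation}\label{gn}
\begin{gathered}
g_n(E):=\Gamma(E)\sG_{E_n}F_n=K(E,E_n)T_n,\\
K(E,E_n)=\frac12\,\chi_{E_n}(k)\Bigl(\frac{Ek}{E_nk_n}\Bigr)^{1/2}\bigl(1+C(k)\bigr).
\end{gathered}
\end{equation}
The real-linear operator $K$ vanishes unless $|E-E_n|\lesssim\delta_n$, and
\begin{equation}\label{Kest}
\norm{\partial_E^i\partial_{E_n}^jK}\lesssim\delta_n^{-i-j}.
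\end{equation}
Since $F_n$ is real, $g_n(E_n)=T_n$. Also $|E-E_n|<\omega/2$ on the support of $g_n$, so for fixed $a$ these supports are disjoint.

The map
\begin{equation}\label{J}
Jf(y)=(2\pi)^{-1/2}\int e^{iyE}\,\Gamma(E)f\,dE
\end{equation}
is an isometry of $PL^2$ into $L^2(\bR;\sh)$, and $Je^{-itB}f(y)=Jf(y-t)$. By Lemma~\ref{shell}(iii) and duality,
\begin{equation}\label{loc}
\norm v_{L^{2,-\sigma}}\lesssim\norm{\jap y^{-\nu}Jv}_2,\qquad v\in PL^2 .
\end{equation}
As $2\nu>1$, this bounds $\cL_I$ for solutions of the homogeneous equation. The $L^3L^6$ bound for such solutions follows from \eqref{disp}, Young's inequality and a $TT^*$ argument, because $\jap t^{-1}\in L^{3/2}$. The $L^\infty L^6$ bound is Sobolev's inequality. Minkowski's inequality then takes care of $f_2$.

It remains to estimate $v(t)=\int_{t_1}^te^{-i(t-s)B}f(s)\,ds$ for the other sources $f$. We have
\[
\norm{Jv(t)(y)}_\sh\le\Theta(y-t),\qquad\Theta(y)=\int_I\norm{Jf(s)(y+s)}_\sh\,ds .
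\]
So by \eqref{loc}, both $\sup_t\norm{v(t)}_2$ and $\cL_I$ are $O(\norm\Theta_2)$. Cauchy--Schwarz in $s$ gives
\begin{equation}\label{CS}
\norm\Theta_2^2\lesssim\int_I\norm{\jap y^\nu Jf(s)}_2^2\,ds .
\end{equation}
For $f=Pf_1$ the integrand is $O(\norm{f_1(s)}^2_{L^{2,\sigma}})$, by Lemma~\ref{shell}(iii). For the part of $G$ with $n\omega\ne m$ it is $O(\sum_n\norm{g_n}^2_{H^1})=O(\gamma(a(s)))$, since the supports are disjoint and $\delta_n\asymp1$.

For a harmonic with $n\omega=m$, \eqref{Kest} gives
\[
\norm{Jf(s)(y)}_\sh\lesssim\gamma(a(s))^{1/2}\,\delta_n(s)\jap{\delta_n(s)y}^{-2}.
\]
Hence, for $0\le\zeta\in L^2(\bR)$,
\[
\int\Theta\zeta\,dy\lesssim\int_I\gamma(a(s))^{1/2}(\mathcal M\zeta)(-s)\,ds\lesssim\gamma_I^{1/2}\norm\zeta_2,
\]
where $\mathcal M$ is the Hardy--Littlewood maximal function.

In each case we have shown $\norm\Theta_2\lesssim\norm\varrho_{L^2(I)}$, where $\varrho=\norm{f_1}_{L^{2,\sigma}}$ or $\varrho=\gamma^{1/2}$. The same proof applies to $\beta f/\varrho$ for any scalar $\beta\in L^2(I)$, with $f/\varrho=0$ where $\varrho=0$. By the homogeneous estimate, the linear map
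\[
\beta\mapsto B^{-1}\int_Ie^{-i(t-s)B}\beta(s)\frac{f(s)}{\varrho(s)}\,ds
\]
is therefore bounded from $L^2(I)$ to $L^3(I;L^6)$. The Christ--Kiselev lemma \cite{CK} states that an integral operator bounded from $L^p$ to $L^q$, $p<q$, remains bounded when its kernel is restricted to $s<t$. Taking $\beta=\varrho$ completes the proof. \qed

\subsection{Proof of Lemma \ref{rad}}

We subtract the trace and divide once more. Extend $g_n$ by zero to all $E\in\bR$ and put
\begin{gather*}
q_n^+=\frac{g_n(E)-T_n}{E-E_n},\qquad q_n^-=\frac{g_n(E)}{E+E_n},\\
w(z)=\frac12\sum_nT_ne^{-in\theta},\qquad Q(z)=\frac12\sum_n\bigl(q_n^+e^{-in\theta}+q_n^-e^{in\theta}\bigr).
\end{gather*}
Then $\Gamma(E)G=w+(E-i\Omega\partial_\theta)Q$ for all $E\in\bR$. Along the path, $\frac d{dt}Q=\Omega\partial_\theta Q+Q'(z)\fz$, where the prime is the real differential in $z$. Therefore
\begin{equation}\label{ibp}
\Gamma(E)D_I=\int_Ie^{itE}w\,dt-i\bigl[e^{itE}Q\bigr]_{t_1}^{t_2}+i\int_Ie^{itE}Q'(z)\fz\,dt .
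\end{equation}

Let $c_n=n\norm{F_n}_{L^{2,4}}+a\norm{\partial_aF_n}_{L^{2,4}}$, so that $\sum_nnc_n\lesssim a^3$ by \eqref{Fest}. We have $\delta_n\gtrsim a^2$ and $|a\partial_aE_n|\lesssim n\delta_n$. For $|E-E_n|\lesssim\delta_n$ write $q_n^+=\int_0^1g_n'(E_n+t(E-E_n))\,dt$. Then \eqref{Gest} and \eqref{Kest} give, for $i,j\in\{0,1\}$ and all $E$,
\[
\norm{\partial_E^i(a\partial_a)^jq_n^\pm}_\sh\lesssim c_n\delta_n^{1/4}\bigl(\delta_n+|E-E_n|\bigr)^{-1-i}.
\]
Integrating in $E$, interpolating and summing over $n$, we find
\[
\norm Q_{H^s(\bR;\sh)}+a\norm{Q'}_{H^s(\bR;\sh)}\lesssim a^{5/2-2s},\qquad0\le s\le1 .
\]
As $\nu<3/4$, the function $Q$ is $C^1$ with values in $H^\nu$ on the whole disc, and $\norm{Q'}_{H^\nu}\lesssim1$. Thus the second term in \eqref{ibp} is $O(\alpha_I^{5/2})$ in $L^2(\bR;\sh)$. The third is $O(\norm\fz_{L^2(I)})$, by the argument giving \eqref{CS}. In other words,
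\begin{equation}\label{planch}
\bigl\lVert JD_I-\sqrt{2\pi}\,(\mathbf 1_Iw)(-\,\cdot)\bigr\rVert_2\lesssim e_I .
\end{equation}
This proves \eqref{rad2}.

The mean of $\pi\norm w_\sh^2$ over $\theta$ is $\gamma$. Hence
\[
p(z)=\Omega^{-1}\int_0^\theta\bigl(\pi\norm{w(ae^{i\vartheta})}_\sh^2-\gamma(a)\bigr)\,d\vartheta
\]
is single valued. From $\norm w_\sh+a\norm{\partial_aw}_\sh\lesssim a^3$ and Cauchy--Schwarz we get $|p|\lesssim a^6$ and $|p'|\lesssim a^2(\norm w_\sh+\gamma^{1/2})$. Integrate $\frac d{dt}p=\pi\norm w_\sh^2-\gamma+p'\fz$ over $I$. With $X=\sqrt\pi\norm w_{L^2(I;\sh)}$ and $Y=\gamma_I^{1/2}$, this gives
\[
|X^2-Y^2|\lesssim\alpha_I^6+(X+Y)\norm\fz_{L^2(I)} .
\]
If $X+Y\le\alpha_I^3$ then $|X-Y|\lesssim e_I$ trivially, and otherwise we divide by $X+Y$ to reach the same conclusion. Together with \eqref{planch} this proves \eqref{rad1}. \qed

\subsection{Proof of Theorem \ref{resol}}\label{subresol}

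\emph{Decomposition.} Let $\widetilde\Phi(z)=\Phi(z)-(\varphi\re z,-\omega\varphi\im z)$. By \eqref{Om} and \eqref{psiest},
\begin{equation}\label{Phiest}
\norm{\widetilde\Phi}_{H^{2,s}}+a\norm{\widetilde\Phi'}_{H^{2,s}}\lesssim a^{5/2-s},\qquad s\in\{0,\sigma\}.
\end{equation}
So $\Phi$ is $C^1$ also at $z=0$, and $z\mapsto\jap{\varphi,\Phi(z)}\in\bR^2$ is a local diffeomorphism there. Hence there is a unique small $C^1$ path $z(t)$ with
\[
(u,\partial_tu)=\Phi(z)+(\eta,\zeta),\qquad\jap{\varphi,\eta}=\jap{\varphi,\zeta}=0 .
\]
Put $v=B\eta+i\zeta$. Then $a+\norm v_2\lesssim\ve$ at all times. By \eqref{KG} and \eqref{profeq},
\[
\dot\eta=\zeta-\Phi_1'\fz,\qquad\dot\zeta=-H\eta+G+\cN-\Phi_2'\fz,\qquad\cN=\lambda(3\phi^2\eta+3\phi\eta^2+\eta^3).
\]
Pairing with $\varphi$ gives $|\fz|\lesssim|\jap{\varphi,\cN}|$. Applying $P$ gives
\begin{equation}\label{veq}
\begin{gathered}
\dot v=-iBv+iG+Pf_1+Pf_2,\\
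f_1=3i\lambda(\phi^2\eta+\phi\eta^2)-B\widetilde\Phi_1'\fz-i\widetilde\Phi_2'\fz,\qquad f_2=i\lambda\eta^3 .
\end{gathered}
\end{equation}
Since $|\phi|\lesssim a\jap x^{-2}$,
\[
\norm{\phi^2\eta}_{L^{2,\sigma}}\lesssim a^2\norm v_{L^{2,-\sigma}},\qquad
\norm{\phi\eta^2}_{L^{2,\sigma}}\lesssim a\norm\eta_4^2\lesssim a\ve^{1/2}\norm\eta_6^{3/2}.
\]
With \eqref{Phiest} we obtain, on every interval $I$,
\begin{equation}\label{R}
\begin{gathered}
\norm\fz_{L^2(I)}+\norm{f_1}_{L^2(I;L^{2,\sigma})}+\norm{f_2}_{L^1(I;L^2)}\lesssim\cR_I,\\
\cR_I:=\alpha_I^2\cL_I+\alpha_I\ve^{1/2}\cS_I^{3/2}+\cS_I^3 .
\end{gathered}
\end{equation}
Let $W(t)=e^{itB}v(t)$. Lemma~\ref{lin} with $c=0$ shows that for $I=[t_1,t_2]$,
\begin{equation}\label{W}
\norm{W(t_2)-W(t_1)-iD_I}_2\lesssim\cR_I .
\end{equation}

\emph{A priori bound.} Take $I=[0,T]$. By \eqref{W}, $\norm{D_I}_2\lesssim\ve+\cR_I$. By \eqref{rad1} and \eqref{R}, also $\gamma_I^{1/2}\lesssim\ve+\cR_I$. Lemma~\ref{lin} now gives
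\[
\cL_I+\cS_I\lesssim\ve+\cR_I\lesssim\ve+(\cL_I+\cS_I)^3 .
\]
The left side is continuous in $T$ and is $O(\ve)$ at $T=0$. Hence, for small $\ve$,
\begin{equation}\label{apriori}
\cL_{[0,\infty)}+\cS_{[0,\infty)}+\gamma_{[0,\infty)}^{1/2}\lesssim\ve .
\end{equation}

\emph{The free wave.} By \eqref{R}, \eqref{apriori} and Lemma~\ref{lin}, $W(t)$ is Cauchy in $L^2$. Call its limit $v_+$. Then $v(t)\to0$ weakly. By \eqref{disp} and density, $\norm\eta_6\to0$, and therefore $\norm\eta_4\to0$ and $\fz\to0$.

Let $B_0=(m^2-\Delta)^{1/2}$. The wave operators for $B$ and $B_0$ exist and are complete, by \cite{Ag} and the invariance principle. So $v(t)-e^{-itB_0}v_0\to0$ in $L^2$ for some $v_0$. The resolvent formula $B^{-1}=\frac2\pi\int_0^\infty(H+s^2)^{-1}ds$ shows that $B^{-1}-B_0^{-1}$ is compact from $L^2$ to $H^1$. Thus $(\eta,\zeta)-(u_+,\partial_tu_+)\to0$ in $H^1\times L^2$, where $u_+=\re B_0^{-1}e^{-itB_0}v_0$.

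\emph{The periodic part.} The function $\gamma(a(t))$ is integrable and uniformly continuous, so it tends to zero. Every accumulation point $z_*$ of $z(t)$ thus has $|z_*|\in Z$. Since $\Phi(z(t))$ stays in a compact subset of $H^1\times L^2$,
\[
\cE(u,\partial_tu)=\cE(\Phi(z(t)))+\tfrac12\norm{v_+}_2^2+o(1).
\]
So $\cE(\Phi(z_*))$ is the same for all $z_*$. It equals $\cE(\Phi(|z_*|))$, because $\Phi(z_*)$ and $\Phi(|z_*|)$ lie on the same periodic solution. By \eqref{Phiest}, the function $a\mapsto\cE(\Phi(a))$ has derivative $\omega^2a+O(a^{5/2})$, so it is strictly increasing for small $a$. Hence $a(t)$ converges to some $a_+\in Z$. If $a_+>0$, then $\dot\theta=\Omega(a)+\im(\fz/z)\to\Omega(a_+)$. If $a_+=0$, we take $\theta(t)=\omega t$ in the statement.

If $u$ is periodic, then $v$ is periodic and tends weakly to zero. So $v=0$, hence $\fz=0$, and $u=\phi(a_+,\Omega(a_+)t+\theta_0)$. The last assertion of the theorem follows, since a nonzero periodic solution does not scatter. \qed

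\subsection{Proof of Proposition \ref{asym}}

\emph{Cases (a) and (b).} Write $\psi=\sum_n\psi_n\cos n\theta$. We claim that for all integers $j\le N+3$,
\begin{equation}\label{order}
\sum_{n\ge j}n^5\norm{F_n}_{L^{2,4}}\lesssim a^j .
\end{equation}
For $j\le3$ this is \eqref{Fest}. Suppose it holds up to some $j\le N+2$, and expand $\phi^3$.

The terms which contain $\psi_N$ but no factor $a\varphi\cos\theta$ are estimated with all three factors in $\jap x^{-2}L^\infty$. In that norm $\psi=O(a^2)$ and $\psi_N=O(a^{-1}\norm{F_N}_{L^{2,4}})$. So these terms sum to $O(a^{\min(N,j)+3})$, which is $O(a^{j+1})$.

In all other terms each $\psi_i$ is bounded by $\norm{F_i}_{L^{2,4}}$. Here we use $L^\infty$ if a factor $\varphi$ is present, and $\jap x^{-2}L^\infty$ otherwise. A factor with harmonic $i$ is then $O(a^{\min(i,j)})$, summably in $i$. Three harmonics contribute to $n\ge j+1$ only if their sum is at least $j+1$, and then so is the sum of the three exponents. This proves \eqref{order}.

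The same count shows that for $3\le n\le N+2$,
\[
F_n=\frac\lambda4\sum_{i+j+l=n}\phi_i\phi_j\phi_l+O(a^{n+1})\quad\text{in }L^{2,4},
\]
where $\phi_1=a\varphi$ and $\phi_i=\psi_i$ for $i\ge3$. For $3\le n<N$ we have $\psi_n=(H-n^2\Omega^2)^{-1}F_n$. By induction, $a^{-n}\psi_n\to\varphi_n$ in $\jap x^{-2}L^\infty$ for these $n$, and $a^{-N}F_N\to\Xi_N$ in $L^{2,4}$.

In case (a), \eqref{Om} gives $k_N=\frac{\sqrt3}2N\norm\varphi_4^2\,a\,(1+o(1))$. Since $\cF f(0)=(2\pi)^{-3/2}\jap{\psi_0,f}$,
\[
\norm{T_N}_\sh^2=\frac{mk_N}{2\pi^2}\,a^{2N}\bigl(\jap{\psi_0,\Xi_N}^2+o(1)\bigr).
\]
The harmonics $n>N$ contribute $O(a^{2N+4})$ to $\gamma$. By \eqref{Gest}, \eqref{dn} and \eqref{order}, $\norm{BG}_{6/5}\lesssim a^{N+1/2}$.

In case (b), $N\Omega<m$. So $T_N=0$ and
\[
\psi_N=R_0(i\kappa)\bigl(1+VR_0(i\kappa)\bigr)^{-1}F_N,\qquad\kappa\asymp a .
\]
Hence $a^{-N}\psi_N\to\varphi_N$ uniformly. In the formula for $F_{N+2}$ the function $\psi_N$ is multiplied by $\varphi^2$, so $a^{-N-2}F_{N+2}\to\Xi_{N+2}$ in $L^{2,4}$. Now \eqref{mu} follows from \eqref{Gest} and from \eqref{order} with $j=N+3$.

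\emph{Case (c).} Here all $d(n\Omega)\asymp1$, and \eqref{fix} gives
\[
f=f^0+a^2f^1+O(a^4)\quad\text{in }\cC_4(L^{2,4}),\qquad f^1=3\lambda\varphi^2\cos^2\theta\;\sU_\omega f^0 .
\]
The series $f^0$ has only the harmonics $1$ and $3$, and $\Gamma(E)f_3^0$ and $\sG_Ef_3^0$ vanish at $E=3\omega$. Moreover $(\Omega-\omega)/a^2$ converges. By Proposition~\ref{div}, the sequence $(a^{-5}T_n)_n$ converges in $\ell^2$, and $\norm{BG}_{6/5}\lesssim a^5$. Finally $f_5^1=\frac34\lambda\varphi^2\varphi_3=\Xi_5$. \qed

\subsection{Proof of Theorem \ref{decay}}

By \eqref{mu}, $0$ is isolated in $Z$, so scattering follows from Theorem~\ref{resol}.

For the decay law we use the notation of Section~\ref{subresol}. By Sobolev's inequality, $\ve\asymp\sa(0)$. By \eqref{Phiest}, $\sa=a(1+O(a^{3/2}))$. It therefore suffices to prove \eqref{law} with $a$ in place of $\sa$, also in the definition of $A$. Put $t_0=a(0)^{-\mu}\ge1$, so that $A(t)\asymp(t_0+t)^{-1/\mu}$. Assume that
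\begin{equation}\label{boot}
A/2\le a\le2A\quad\text{on }[0,T].
\end{equation}
Then $\gamma_{[t,T]}\lesssim A(t)^2$.

Below, $\epsilon(t)$ denotes various nonincreasing functions, independent of $T$, which tend to zero as $t\to\infty$, and for which $\epsilon(0)\to0$ as $\ve\to0$, uniformly in the data. Positive powers of $A(t)$ are of this type. By \eqref{apriori}, so is $\cL_{[t,\infty)}$.

\emph{Step 1: radiation emitted at early times.} We have
\[
|\cN|+|\nabla\cN|\lesssim(\phi^2+\eta^2)(|\eta|+|\nabla\eta|)+|\nabla\phi|(|\phi\eta|+\eta^2).
\]
Since $\norm\phi_{H^2}\lesssim\ve$ and $|\phi|\lesssim\ve\jap x^{-2}$, H\"older's inequality gives
\[
\norm\cN_{W^{1,6/5}}\lesssim\ve^2\norm v_{L^{2,-\sigma}}+\ve\norm\eta_6^2 .
\]
Also $H^{2,\sigma}\subset W^{2,6/5}$, and $\norm{BG}_{6/5}\lesssim\gamma^{1/2}$ by \eqref{mu}. So \eqref{Phiest}, \eqref{R} and \eqref{apriori} yield
\[
\norm{Bv(0)}_{6/5}+\norm{B(iG+Pf_1+Pf_2)}_{L^2([0,\infty);L^{6/5})}\lesssim\ve .
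\]
By Duhamel's formula and \eqref{disp},
\begin{equation}\label{past}
\norm{B^{-1}e^{-itB}W(\tau)}_6\lesssim\ve\jap\tau^{1/2}\jap t^{-1},\qquad0\le\tau\le t/2 .
\end{equation}

\emph{Step 2: the remainder.} For $t\le t_0$ we have $\cS_{[t,T]}\lesssim\ve\lesssim A(t)$. For $t\ge t_0$, write $v(s)$ as $e^{-isB}W(t/2)$ plus a Duhamel integral starting at $t/2$. Then \eqref{past} and Lemma~\ref{lin} give
\[
\cS_{[t,T]}\lesssim t^{-1/6}+A(t)+\cR_{[t/2,T]}\lesssim A(t)^{5/6}+\ve^2\cS_{[t/2,T]},
\]
where we used $\mu\ge5$ and \eqref{apriori}. Since $A(t/2)\le2A(t)$, we may divide by $A(t)^{5/6}$, take the supremum over $t\le T$, and absorb the last term. Thus
\begin{equation}\label{Rsmall}
\cS_{[t,T]}\lesssim A(t)^{5/6},\qquad
\cR_{[t,T]}\lesssim A(t)^2\cL_{[t,\infty)}+A(t)^{9/4}\le\epsilon(t)A(t)^2 .
\end{equation}

\emph{Step 3: the energy balance.} Let $I=[t_1,t_2]\subset[0,T]$ and write $A=A(t_1)$. By \eqref{R} and \eqref{Rsmall}, $e_I\le\epsilon(t_1)A^2$. So \eqref{rad1} gives
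\begin{equation}\label{DI}
\norm{D_I}_2\lesssim A,\qquad\norm{D_I}_2^2=2\gamma_I+O(\epsilon(t_1)A^2).
\end{equation}
We next show that
\begin{equation}\label{cross}
|\jap{W(t_1),D_I}|\le\epsilon(t_1)A^2 .
\end{equation}
Let $\tau=\frac12\min(t_1,t_1^{1/2})$ and $I'=[\tau,t_1]$. Then $A(\tau)^2\lesssim A$, so $e_{I'}+\cR_{I'}\le\epsilon(\tau)A$. By \eqref{W} and \eqref{rad2},
\[
|\jap{W(t_1)-W(\tau),D_I}|\lesssim\cR_{I'}A+|\jap{D_{I'},D_I}|\le\epsilon(\tau)A^2 .
\]
This is acceptable, since $\tau\to\infty$ with $t_1$. By \eqref{past} and \eqref{mu},
\begin{align*}
|\jap{W(\tau),D_I}|&\le\int_I\norm{B^{-1}e^{-itB}W(\tau)}_6\norm{BG}_{6/5}\,dt\\
&\lesssim\int_{t_1}^\infty\jap t^{-3/4}A(t)^{1+\mu/2}\,dt\lesssim A^{1+\mu/4}\le A^{9/4}.
\end{align*}
This proves \eqref{cross}. From \eqref{W} and \eqref{Rsmall}--\eqref{cross},
\[
\tfrac12\norm{v(t_2)}_2^2-\tfrac12\norm{v(t_1)}_2^2=\gamma_I+O(\epsilon(t_1)A^2).
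\]
On $I$ we have $\norm\eta_4^4\le\norm\eta_2\norm\eta_6^3\lesssim A^{5/2}$. With \eqref{Phiest}, the conserved energy is therefore $\frac12\omega^2a^2+\frac12\norm v_2^2+O(A^{5/2})$. Consequently
\begin{equation}\label{balance}
\frac{\omega^2}2\bigl(a(t_1)^2-a(t_2)^2\bigr)=\int_{t_1}^{t_2}\gamma(a(t))\,dt+O\bigl(\epsilon(t_1)A(t_1)^2\bigr).
\end{equation}

\emph{Step 4: integration.} Let $c=\mu\gamma_0\omega^{-2}$, and define $s_j$, $j\ge0$, by $A(s_j)^{-\mu}=2^jt_0$. On $[s_j,s_{j+1}]\cap[0,T]$ put $y(t)=a(s_j)^2-2\omega^{-2}\int_{s_j}^t\gamma$. By \eqref{boot} and \eqref{balance}, $y=a^2(1+O(\epsilon(s_j)))$. By \eqref{mu},
\[
\frac d{dt}\,y^{-\mu/2}=\mu\omega^{-2}y^{-1-\mu/2}\gamma(a)=c\bigl(1+O(\epsilon(s_j))\bigr).
\]
Hence $a(t)^{-\mu}-a(s_j)^{-\mu}=c(t-s_j)+O(\epsilon(s_j)2^jt_0)$. Summing over the intervals, we find for $s_j\le t\le\min(s_{j+1},T)$ that
\[
\Bigl|\frac{A(t)^\mu}{a(t)^\mu}-1\Bigr|\lesssim\sum_{i\le j}2^{i-j}\epsilon(s_i).
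\]
The sum is at most $2\epsilon(0)$ and tends to zero as $j\to\infty$. For small $\ve$ this improves \eqref{boot}. By continuity \eqref{boot} holds for all $T$, and \eqref{law} follows.

Finally, $Pu=P\psi+\eta$ and $\norm\psi_6\lesssim a^{5/2}$. Start Duhamel's formula at $t/2$. We use \eqref{past} for the initial term, \eqref{disp} for $G$, and Lemma~\ref{lin} for $f_1$ and $f_2$. This gives
\[
\norm{\eta(t)}_6\lesssim\ve\jap t^{-1/2}+A(t)^{1+\mu/2}\log(2+t)+\cR_{[t/2,t]}\lesssim\ve\jap t^{-1/2}+A(t)^2,
\]
which completes the proof. \qed

\section{Application to radial potential wells}\label{sec4}

We verify the condition $\gamma_0>0$ at the threshold for two classes of potentials. If $-\varkappa^2$ is the eigenvalue of $h$, then $m=N\omega$ means $m^2=\varkappa^2N^2/(N^2-1)$.

\begin{proposition}
Let $V$ satisfy Assumption~\ref{ass} and be a nondecreasing function of $|x|$. If $m=3\omega$ and $\lambda=-1$, then $\gamma_0>0$. Thus Theorem~\ref{decay} gives the law $t^{-1/5}$ for every such potential.
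\end{proposition}

\begin{proof}
Both $\varphi$ and $\psi_0$ are radial. We have $(r^2\varphi')'=r^2(V+\varkappa^2)\varphi$. The right side changes sign once, from negative to positive, and $r^2\varphi'$ vanishes at $0$ and at infinity. So $\varphi$ is strictly decreasing.

By Sturm's oscillation theorem $\psi_0$ has exactly one zero $r_0$. It is negative for $r<r_0$ and positive for $r>r_0$. Also $\varkappa^2\jap{\psi_0,\varphi}=-\jap{\psi_0,h\varphi}=0$. Therefore
\[
\jap{\psi_0,\varphi^3}=\int\psi_0\,\varphi\,\bigl(\varphi^2-\varphi(r_0)^2\bigr)\,dx<0 .\qedhere
\]
\end{proof}

\begin{proposition}
Let $V_0\le0$ be a nonzero smooth radial function supported in the unit ball. Let $g_c$ be the largest $g$ with $-\Delta+gV_0\ge0$, and fix an odd $N\ge3$. If $V=gV_0$ with $g>g_c$ sufficiently close to $g_c$, and $m=N\omega$, then Assumption~\ref{ass} holds and $\gamma_0>0$ for both signs of $\lambda$.
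\end{proposition}

\begin{proof}
The top eigenvalue $1/g_c$ of $|V_0|^{1/2}(-\Delta)^{-1}|V_0|^{1/2}$ is simple and isolated. So the Birman--Schwinger principle gives Assumption~\ref{ass}, and $\varkappa\to0$ as $g\downarrow g_c$. All limits below refer to $g\downarrow g_c$.

Let $y(r,e)$ solve $-y''+gV_0y=ey$ with $y(0)=0$ and $y(1)=1$. At $(g,e)=(g_c,0)$ this is a positive function $Y$ with $Y=1$ for $r\ge1$, and $y$ is smooth in $(g,e)$ near that point. Since $y'(1,-\varkappa^2)=-\varkappa$, we have $y'(1,e)=-\varkappa+O(\varkappa^2)$ whenever $e=O(\varkappa^2)$.

For $3\le n\le N$ we have $m^2-n^2\omega^2=b_n^2\varkappa^2$, with $b_n\in[0,1)$ independent of $g$. Let $y_+$ be the solution at $e=-b_n^2\varkappa^2$ which equals $\exp(-b_n\varkappa(r-1))$ for $r\ge1$. The Wronskian is $y'y_+-yy_+'=-(1-b_n)\varkappa+O(\varkappa^2)$. Hence the radial Green function $\mathcal G_n$ satisfies
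\[
\varkappa\,\mathcal G_n(r,s)\to-\frac{Y(r)Y(s)}{1-b_n},\qquad
|\varkappa\,\mathcal G_n(r,s)|\lesssim\min(r,1)\cdot
\begin{cases}\exp(-b_n\varkappa|r-s|),&n<N,\\ \jap{\varkappa s},&n=N.\end{cases}
\]

Normalize $\varphi_1$ by $r\varphi_1=y(r,-\varkappa^2)$. This only multiplies each $\Xi_n$ by a positive number. By \eqref{RS} and induction, $\varkappa^{(n-1)/2}r\varphi_n=O(\min(r,1))$ for $n\le N$. If $n<N$, the bound has an extra factor $\exp(-c\varkappa r)$ with some $c>0$. Dominated convergence then gives, pointwise,
\[
\varkappa^{(n-1)/2}r\varphi_n\to c_nY\quad(n\le N),\qquad
\varkappa^{(n-3)/2}r\,\Xi_n\to\frac{\lambda p_n}4\frac{Y^3}{r^2}\quad(n\le N+2),
\]
where
\[
c_1=1,\qquad p_n=\sum_{i+j+l=n}c_ic_jc_l,\qquad c_n=-\frac{\lambda p_n}{4(1-b_n)}\int_0^\infty\frac{Y^4}{r^2}\,dr .
\]
By induction $c_n$ has the sign of $(-\lambda)^{(n-1)/2}$. So all terms of $p_n$ have the same sign, and $p_n\ne0$.

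In cases (a) and (b), $\gamma_0$ is a positive multiple of the square of
\[
\int_0^\infty y(r,0)\,r\,\Xi_N\,dr\qquad\text{and}\qquad\int_0^\infty y(r,e)\,r\,\Xi_{N+2}\,dr,
\]
respectively, where $e=(N+2)^2\omega^2-m^2\asymp\varkappa^2$. We have $|y(r,0)|\lesssim\jap{\varkappa r}$ and $|y(r,e)|\lesssim1$, and both functions tend to $Y$. After multiplication by $\varkappa^{(n-3)/2}$, with $n=N$ and $n=N+2$ respectively, the integrals converge to $\frac\lambda4p_n\int_0^\infty Y^4r^{-2}dr\ne0$.
\end{proof}

\appendix
\section{Estimates for the generalized Fourier transform}\label{app}

For $r>0$ put $d_r=r/\jap r$, $\Sigma_r=\{\xi:||\xi|-r|<d_r/2\}$, and
\[
\norm g_{j,r}=\sum_{|\alpha|\le j}d_r^{|\alpha|-3/2}\norm{\partial^\alpha g}_{L^2(\Sigma_r)} .
\]
One obtains an equivalent norm, uniformly in $r$, by replacing the fields $d_r\partial_\xi$ with $d_r\partial_\rho$ and $d_r/r$ times the rotation fields. Let $\Lambda$ consist of the numbers $(4/5)^l$ and $1+l/4$, $l=0,1,\dots$. Choose a radial partition of unity $(\beta_r)_{r\in\Lambda}$ on $\bR^3\setminus\{0\}$, with $\beta_r$ supported in $\Sigma_r$ and $|\partial^\alpha\beta_r|\lesssim d_r^{-|\alpha|}$.

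Let $\tau_\rho f=\hat f(\rho\,\cdot)\in\sh$, where the Fourier transform is unitary. For $\rho>0$,
\begin{equation}\label{trace}
\norm{\partial_\rho^j\tau_\rho f}_\sh\lesssim\jap\rho^{-1}\norm f_{L^{2,j+2}},\qquad
\norm{\partial_\rho^jM(\pm\rho)}_{L^{2,s}\to L^{2,s}}\lesssim1\quad(s\ge j+2).
\end{equation}
The first bound is the trace theorem applied to $x^\alpha f$. The second follows from the case $j=0$, because the kernel of $\partial_\rho^lR_0$ is $O(|x-y|^{l-1})$.

\begin{lemma}\label{shell}
\begin{itemize}
\item[\rm(i)] For integers $j\ge2$,
\[
\sup_{r>0}\norm{\cF f}_{j,r}^2+\sum_{r\in\Lambda,\,r>1}\norm{\cF f}_{j,r}^2\lesssim\norm f_{L^{2,j}}^2 .
\]
\item[\rm(ii)] If $g$ is supported in $\Sigma_r$, then
\[
\norm{\jap{d_rx}^2\cF^*g}_2\lesssim d_r^{3/2}\norm g_{2,r},\qquad\norm{\jap{d_rx}^2\cF^*g}_\infty\lesssim rd_r^2\norm g_{2,r}.
\]
\item[\rm(iii)] The map \eqref{J} satisfies $\norm{\jap y^\nu Jf}_2\lesssim\norm f_{L^{2,\sigma}}$.
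\item[\rm(iv)] There are antilinear operators $C(k)$ on $\sh$, bounded together with all their derivatives in $k>0$, such that $\Gamma(E)\bar f=C(k)\Gamma(E)f$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) We have $\cF f(\rho\,\cdot)=\tau_\rho f-\tau_\rho q(\rho)$ with $q(\rho)=M(\rho)VR_0(\rho)f$. For the first term the claim follows from $\hat f\in H^j$. On small shells we also use $\hat f\in L^\infty$ and $\nabla\hat f\in L^6$.

Let $\tilde f(x,s)$ be the mean of $f$ over the sphere of radius $s$ about $x$. Then $R_0(\rho)f(x)=\int_0^\infty e^{i\rho s}s\tilde f(x,s)\,ds$. By Plancherel's theorem, its norm in $H^j(\bR_\rho)$ is $O(\jap x^j\norm f_{L^{2,j}})$. So $\norm q_{H^j(\bR;L^{2,j+2})}\lesssim\norm f_{L^{2,j}}$.

On $\Sigma_r$, a derivative $\partial_\xi^\alpha$ of the second term is a sum of terms $\tau_\rho(x^\beta q^{(l)}(\rho))$, with $l+|\beta|\le|\alpha|$ and coefficients $O(d_r^{l-|\alpha|})$. By \eqref{trace}, each contributes to $\norm{\cF f}_{j,r}$ at most a constant times
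\[
d_r^{l-1/2}\norm{q^{(l)}}_{L^2(|\rho-r|<d_r/2;\,L^{2,j+2})} .
\]
This proves (i). For $l=0$ and small $r$ we use that $q$ is bounded in $\rho$.

(ii) Taking adjoints,
\[
\cF^*g=\check g-\int R_0(-\rho)p(\rho)\,d\rho,\qquad p(\rho)=\rho^2M(-\rho)V\tau_\rho^*g(\rho\,\cdot).
\]
The bounds for $\check g$ follow from Plancherel's theorem, Cauchy--Schwarz and $|\Sigma_r|\asymp r^2d_r$. By \eqref{trace},
\[
\sum_{l\le2}d_r^l\norm{p^{(l)}}_{L^2(\bR;L^{2,4})}\lesssim d_r^{5/2}\norm g_{2,r}.
\]
The integral term is a constant times $\int\hat p(|x-y|,y)\,|x-y|^{-1}dy$, where $\hat p$ is the Fourier transform in $\rho$. We use $\jap{d_rx}\lesssim\jap{d_r(x-y)}\jap y$. Minkowski's inequality in $y$ and Plancherel's theorem in $|x-y|$ bound the weighted $L^2$ norm by $Cd_r^{5/2}\norm g_{2,r}$. Moreover
\[
\jap{d_rs}^2|\hat p(s,y)|\lesssim d_r^{1/2}\sum_{l\le2}d_r^l\norm{p^{(l)}(\cdot,y)}_{L^2(\bR)} .
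\]
So Cauchy--Schwarz in $y$ bounds the weighted supremum by $Cd_r^3\norm g_{2,r}$, and $d_r\le r$.

(iii) Let $\norm f_{L^{2,2}}=1$. For $r\le1$, part (i) shows that $E\mapsto\beta_r(k)\Gamma(E)f$ has norm $O(r^{3/2})$ in $L^2(\bR;\sh)$ and $O(r^{-1/2})$ in $H^1(\bR;\sh)$. Its $H^s$ norm is thus $O(r^{3/2-2s})$, which is summable if $s<3/4$. The sum over $r>1$ is bounded in $H^1$. Hence $\Gamma(\cdot)$ maps $L^{2,2}$ into $H^s(\bR;\sh)$ for $s<3/4$. It also maps $L^2$ into $L^2(\bR;\sh)$. Interpolation gives (iii), because $\nu<\frac\sigma2\cdot\frac34$.

(iv) From $R_0(k)-R_0(-k)=\pi ik\,\tau_k^*\tau_k$ we get
\[
\tau_kM(k)=S(k)\,\tau_kM(-k),\qquad S(k)=1-\pi ik\,\tau_kM(k)V\tau_k^* .
\]
Since $M(-k)\bar f=\overline{M(k)f}$, the identity holds with $C(k)T=S(k)\overline{T(-\,\cdot)}$. The bounds follow from \eqref{trace}.
\end{proof}

\end{document}
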